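\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=430pt,textheight=630pt,centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\check{Q}}
\newcommand{\dA}{\mathrm{dA}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\kk}{\mathrm{k}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\oo}{\mathrm{o}}
\newcommand{\eps}{\varepsilon_m}
\renewcommand{\Re}{\operatorname{Re}}
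\numberwithin{equation}{section}

\begin{document}

\title{Global asymptotics of the polynomial Bergman kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotics of the polynomial Bergman kernel $\kk(z,w)$ of an exponentially varying planar weight for points at arbitrary distance, inside as well as outside the droplet. The kernel is the sum of the local Bergman kernel, present only in an explicit region of $\C^2$, and an edge term whose size is given by the heights of two mountain passes. This yields the exact exponential rate of the correlations in the random normal matrix model, the exact size of the error in the bulk expansion of the one-point function, and the limit distribution of the zeros of $\kk(\cdot,w)$ as $w$ moves. For droplets bounded by an analytic Jordan curve, we compute the edge term with relative error $\OO(1/m)$. The results cover Hele-Shaw potentials with any number of macroscopic point charges, and small droplets of general real-analytic potentials. The exponential rates require no regularity of the boundary, and the rate for the one-point function holds for droplets of any topology.
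\end{abstract}
\maketitle

\section{Overview}

In \cite{HW-B}, Hedenmalm and Wennman set out a program whose goal is a global asymptotic formula for the polynomial Bergman kernel $\kk(z,w)$ and for the one-point function of the random normal matrix model. They also asked how the zeros of $\kk(\cdot,w)$ move with $w$. For general potentials, the known expansions describe the kernel near the diagonal, and when both points lie outside the droplet or near its boundary. At the remaining pairs of points the kernel is hidden below the error terms of these expansions, and it has been computed only in a few solvable models.

We determine the kernel at these pairs. For instance, let the weight be $\e^{-mQ}$ with $Q=|z|^2-2\Re V$, and let $\KK$ be the correlation kernel. We attach to each interior point $z$ of the droplet a number $\cA(z)>0$, the height of a mountain pass, and show that inside the droplet, on the exponential scale,
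\[
|\KK(z,w)|^2\approx \e^{-m\min\{|z-w|^2,\ \cA(z)+\cA(w)\}},
\qquad m-\KK(z,z)\approx \e^{-m\cA(z)}.
\]
Thus the Gaussian decay of correlations stops at a definite distance, beyond which two bulk points communicate through the edge.

The results are stated in \S\ref{s:results}. Theorem~\ref{thm:rate} gives the rate on all of $\C^2$, Theorem~\ref{thm:density} treats the one-point function, Corollary~\ref{cor:zeros} describes the zeros, and Theorem~\ref{thm:global} is the global formula. We study the mountain pass problem in \S\ref{s:landscape}. In \S\ref{s:split} we write the kernel as a local kernel minus an inner product of two remainders, which gives the upper bounds. The main difficulty is to rule out cancellation in these exponentially small terms, and this is done in \S\ref{s:lower}. The proofs are completed in \S\ref{s:proofs}--\ref{s:global}.

We stop short of the full program in three respects. Off the diagonal, the droplet must have connected complement. Outside the Hele-Shaw class, it must be small. Finally, Theorem~\ref{thm:global} gives only the leading coefficient of the edge term, and it omits the transition zones, such as the boundary of the droplet.

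\section{The kernel through a mountain pass problem}
\label{s:results}

\subsection{The setting}
We write $\dA=\pi^{-1}\dd x\,\dd y$ and $\varDelta=\partial\bar\partial$. Let $X$ be either the plane or the closure of a bounded Jordan domain, the latter being the cut-off of \cite{EF}. The potential $Q:X\to(-\infty,+\infty]$ is continuous, and $Q=+\infty$ off $X$. We fix $\tau>0$, assume that $\liminf_{z\to\infty}Q(z)/\log|z|^2>\tau$, and let $n=\tau m\to\infty$. Norms and inner products are those of $L^2(\e^{-mQ}\dA)$; our $Q$ is the $2Q$ of \cite{HW-B}. The space $\cP_n$ of polynomials of degree less than $n$ has reproducing kernel $\kk(z,w)=\kk_w(z)$, and
\[
\KK(z,w)=\kk(z,w)\,\e^{-m(Q(z)+Q(w))/2}.
\]

Let $\cQ$ be the largest subharmonic minorant of $Q$ which grows at most like $\tau\log|z|^2+\OO(1)$, and put
\[
R=Q-\cQ,\qquad S=\{R=0\},\qquad \Omega=\C\setminus S .
\]
We call $S$ the droplet and denote its interior by $S^\circ$. The polarization $\psi(u,\bar z)$ of $Q$ is holomorphic in both arguments and satisfies $\psi(z,\bar z)=Q(z)$. The diastasis is
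\[
\cD(u,z)=Q(u)+Q(z)-2\Re\psi(u,\bar z).
\]
We consider two classes of potentials, each with a simply connected domain $D\supset S$.

\smallskip
\noindent\textbf{(H)} \emph{Hele-Shaw potentials.} On $X$ we have
\[
Q=|z|^2-2\Re V,\qquad V(z)=V_0(z)+\sum_j c_j\log(z-\alpha_j),
\]
with a polynomial $V_0$ and finitely many charges $c_j>0$. We exclude the classical case that $V$ is affine. The domain $D$ is the interior of $X$, and $\tau$ is arbitrary, subject to $S\subset D$. Here $\psi(u,\bar z)=u\bar z-V(u)-\overline{V(z)}$ and $\cD(u,z)=|u-z|^2$.

\smallskip
\noindent\textbf{(A)} \emph{Real-analytic potentials.} The minimum of $Q$ is attained only at the origin, which is interior to $X$, and $Q(0)=0$. Near the origin $Q$ is real-analytic with $\varDelta Q>0$, and $\psi(\cdot,0)$ is not constant. The domain $D$ is a small disk about the origin, and $\tau<\tau_0(Q)$.

\smallskip
The \emph{local kernel} is
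\[
L_z(u)=m\,b(u,\bar z)\,\e^{m\psi(u,\bar z)}.
\]
In case (H), $b=1$, and the same branch of $V$ is used at $u$ and $z$. In case (A), $b=\partial_1\partial_2\psi+\OO(1/m)$ is the Hermitian analytic symbol of the Bergman kernel, recalled in \S\ref{s:notation}.

\subsection{The mountain pass problem}
For $z\in S^\circ$ we consider the \emph{landscape}
\begin{equation}\label{eq:landscape}
\Lambda_z(u)=\cD(u,z)-R(u)=Q(z)-2\Re\psi(u,\bar z)+\cQ(u),\qquad u\in D.
\end{equation}
It has a strict local minimum with value $0$ at $u=z$. For $t>0$, let $G_z(t)$ be the component of $\{\Lambda_z<t\}$ which contains $z$.

\begin{problem}\label{problem}
Find the supremum $\cA(z)$ of the levels $t$ for which $G_z(t)\Subset D$ and $G_z(t)$ contains no charge and no critical point of $\Lambda_z$ other than $z$.
\end{problem}

We call $G_z=G_z(\cA(z))$ the \emph{valley} of $z$, and say that it is \emph{confined} if $G_z\Subset D$.

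\begin{prop}\label{prop:valley}
All valleys are confined in case \textup{(H)} with $X=\C$, and in case \textup{(A)}. In the latter case $\Omega$ is connected, and $\sup_{S^\circ}\cA\to0$ as $\tau\to0$. A confined valley is a Jordan domain. Its boundary contains a finite, positive number of critical points of $\Lambda_z$, all in $\Omega$.
\end{prop}

In case (H) with a cut-off, \emph{we assume that all valleys are confined}. The critical points on $\partial G_z$ are the \emph{passes} of $z$. The \emph{skeleton} $\Sigma\subset S^\circ$ consists of the points which have several passes or a degenerate one. As an illustration, for $Q=|z|^2$ and $\tau=1$ the pass of $z\ne0$ is $1/\bar z$, the valley is bounded by a Szeg\H{o} curve, and $\cA(z)=|z|^2-1-\log|z|^2$.

\subsection{The main results}
Put $\cA=R$ off $S^\circ$, and let
\[
U_0=Q-\cA\quad\text{on }S^\circ,\qquad U_0=\cQ\quad\text{off }S^\circ.
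\]
The \emph{Gaussian region} $\cG\subset\C^2$ consists of the pairs $z,w\in S^\circ$ with $\cD(z,w)\le\cA(z)+\cA(w)$, and of the pairs where one point lies in the closed valley of the other. On $\cG$, the branch of $V$ in $L_w(z)$ is continued along the segment $[z,w]$ in the first case, and within the closed valley in the second. Define
\[
U(z,w)=\begin{cases}2\Re\psi(z,\bar w),&(z,w)\in\cG,\\ U_0(z)+U_0(w),&(z,w)\notin\cG.\end{cases}
\]

\begin{thm}\label{thm:rate}
Assume that $\Omega$ is connected. For every $w\notin\partial S$,
\[
\frac1m\log|\kk(\cdot,w)|^2\longrightarrow U(\cdot,w)\qquad\text{in }L^1_{\rm loc}(\C),
\]
and the convergence also holds jointly, in $L^1_{\rm loc}(\C^2)$.
\end{thm}

In other words, $|\KK(z,w)|^2$, which is minus the truncated two-point function, decays at the exact rate $\cD(z,w)$ on $\cG$ and at the rate $\cA(z)+\cA(w)$ elsewhere. The droplet may have several components, cusps and double points. On the diagonal, it may have holes as well.

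\begin{thm}\label{thm:density}
For a droplet of any topology, locally uniformly on $S^\circ$,
\[
m\,b(z,\bar z)-\KK(z,z)=\e^{-m\cA(z)+\oo(m)}.
\]
\end{thm}

We turn to the zeros. The \emph{Szeg\H{o} curve} of $w$ is
\[
Z_w=\{z:\ (z,w)\in\cG,\ \cD(z,w)=\cA(z)+\cA(w)\}.
\]
Like $\Sigma$, it is covered by countably many analytic arcs and points, apart from its intersection with $\partial S$. A point of $\partial S$ is \emph{regular} if near it $\partial S$ is an analytic arc with $S$ on exactly one side.

\begin{cor}\label{cor:zeros}
Assume that $\Omega$ is connected and $w\notin\partial S$. The zero counting measure of $\kk(\cdot,w)$, divided by $m$, converges weakly to $\nu_w=\varDelta U(\cdot,w)$, a measure of mass $\tau$. Its support lies in the union of $Z_w$, $\Sigma$ and the non-regular points of $\partial S$. We have $\nu_w(\Omega)>0$ if and only if $w\in S^\circ$.
\end{cor}

\begin{rem}
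The upper bound in Theorem~\ref{thm:rate} holds for all droplets, but equality can fail when there are holes. For $Q=|z|^2-c\log|z|^2$ the kernel depends only on $z\bar w$, while $U(z,w)=\cQ(z)+\cQ(w)$ does not, for $z$ in the hole and $w$ outside.
\end{rem}

\subsection{The global formula}
Suppose now that $S$ is a closed Jordan domain with real-analytic boundary. Let $\phi$ map $\Omega$ conformally onto $\{|\zeta|>1\}$, with $\phi(\infty)=\infty$ and $\phi'(\infty)>0$. Put
\[
E=\sqrt{\phi'}\,\e^{\mathcal H+mg}\qquad\text{on }\Omega.
\]
Here $\mathcal H$ is bounded and holomorphic with $\Re\mathcal H=\frac14\log\varDelta Q$ on $\partial S$, the function $g-\tau\log\phi$ is bounded and holomorphic, $2\Re g=\cQ$, and both bounded functions are real at infinity.

A point of $\Omega$ has a single \emph{branch}, namely $(\phi,E)$. A point $z_0\in S^\circ$ with nondegenerate passes has one branch for each pass. If $v=v(z)$ continues that pass as a critical point of $\Lambda_z$ for $z$ near $z_0$, the branch is
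\begin{equation}\label{eq:branch}
\overline{\phi_v(z)}=\frac1{\phi(v)},\qquad
\overline{E_v(z)}=\frac{L_z(v)\,\phi'(v)}{\ii m\,\phi(v)E(v)\sqrt{\partial^2\Lambda_z(v)}}.
\end{equation}
The root is chosen so that $-\ii/\sqrt{\partial^2\Lambda_z(v)}$ points out of the valley.

\begin{thm}\label{thm:global}
Let $S$ be as above and $z_0,w_0\notin\partial S$. Assume that all passes of these points are nondegenerate, and that neither point is a pass of the other. Then, uniformly for $(z,w)$ near $(z_0,w_0)$,
\[
\kk(z,w)=1_{\cG}(z_0,w_0)\,L_w(z)+\sqrt{\frac m{2\pi}}\,\sum_{v,v'}
\frac{E_v(z)\,\overline{E_{v'}(w)}}{\phi_v(z)\overline{\phi_{v'}(w)}-1}\Big(1+\OO\big(\tfrac1m\big)\Big),
\]
where the sum runs over the branches at $z_0$ and at $w_0$.
\end{thm}

For example, in case (H), for $z\in S^\circ\setminus\Sigma$ with pass $v$, we get
\[
\KK(z,z)=m-\sqrt{\frac m{2\pi}}\,\frac{|\phi'(v)|}{|\phi(v)|^2-1}\,
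\frac{\e^{-m\cA(z)}}{|\partial^2R(v)|}\Big(1+\OO\big(\tfrac1m\big)\Big).
\]

\subsection{Related work}
Near the diagonal in the bulk, the kernel is described by \cite{BBS,AHM}, with exponentially small errors for analytic weights in \cite{RSV,DHS}. At larger distances, the general results are upper bounds, as in \cite{AHM}. The exterior asymptotics of the orthogonal polynomials are due to Hedenmalm and Wennman \cite{HW-ONP}; see also \cite{Hed,HW-B}. For the kernel with both points outside the droplet or near its boundary, see \cite{HW-OFF} and Ameur--Cronvall \cite{AC}. The case $z_0,w_0\in\Omega$ of Theorem~\ref{thm:global} is contained in those works. Global asymptotics are known for the Ginibre kernel, going back to Szeg\H{o} \cite{Sz}, and for the elliptic Ginibre kernel \cite{LR,ADM}, through explicit formulas. The orthogonal polynomials, which correspond to $w=\infty$, have been analyzed inside the droplet for special potentials; see \cite{El,BK,BS,BBLM,KKL}.

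Several of our tools are borrowed. The Cauchy transforms of \S\ref{s:split} come from the $\bar\partial$-problem of Its--Takhtajan \cite{IT} and from the Berezin potential problem of \cite{HW-B}. Contour integrals were used to reach the interior for Carleman polynomials in \cite{DM}. The role of the pass resembles tunnelling for the Witten Laplacian \cite{HSj}. The rescaling at a maximum point in Lemma~\ref{lem:cancel} is in the spirit of Wiman--Valiron theory and of Zalcman's lemma.

\subsection{Notation and potential theoretic background}
\label{s:notation}
The symbol $\eps$ stands for any exponentially small quantity. Statements about $z$ near a base point $z_0$ are uniform in a neighborhood, which may shrink from line to line. We put
\[
N(z)=\e^{mU_0(z)/2},\qquad \cC F(u)=\int\frac{F(\xi)}{u-\xi}\,\dA(\xi),
\]
so that $\bar\partial\cC F=F$. The orthogonal projection onto $\cP_n$ is $\Pi$. On a disk in $\Omega$, we write $\cQ=2\Re g$ with $g$ holomorphic.

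The following facts are standard \cite{ST,HM,PSU}. The set $S$ is compact and $\partial S$ has zero area. The function $\cQ$ is of class $C^{1,1}$, is harmonic in $\Omega$, and equals $\tau\log|z|^2+\OO(1)$ at infinity, and $\nabla R=0$ on $S$. The Bernstein--Walsh inequality and the $n$-th root asymptotics on the diagonal read
\begin{equation}\label{eq:BW}
|q|^2\le Cm\|q\|^2\e^{m\cQ}\quad(\deg q\le n),\qquad
\kk(w,w)=\e^{m\cQ(w)+\oo(m)}\quad(w\in\Omega),
\end{equation}
the latter locally uniformly.

We need one consequence of H\"ormander's estimate \cite[Theorem 4.4.2]{Ho1}. If $F\in L^2$ is supported in a compact set $T$, there is $s\in\cC F+\cP_n$ with
\begin{equation}\label{eq:Hor}
\|s\|^2+\int_T|s|^2\e^{-m\cQ}\dA\le C_T\int|F|^2\e^{-m\cQ}\dA .
\end{equation}
Indeed, with $\varphi=(m-1/\tau)\cQ$ that theorem solves $\bar\partial s=F$ with $\int|s|^2\e^{-\varphi}(1+|z|^2)^{-2}\dA\le\int|F|^2\e^{-\varphi}\dA$. This forces $s=\OO(z^{n-1})$ at infinity, and for large $m$ the weight on the left dominates a fixed multiple of $\e^{-mQ}$.

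In case (A) we use \cite[Theorem 1.1]{DHS} in the following form. There are small neighborhoods $D\Subset Y$ of the origin, a symbol $b$ as above, and $c>0$, all independent of $\tau$, such that for large $m$
\begin{equation}\label{eq:DHS}
|f(z)-\langle f,1_YL_z\rangle|\le \e^{m(Q(z)-c)/2}\|1_Yf\|
\end{equation}
for $z\in D$ and $f$ holomorphic on $Y$. We take $Y$ so small that on a disk containing it, $\cD(\cdot,z)$ is strictly convex, $\partial_1\partial_2\psi\neq0$, and the maps $\partial_1\psi(u,\cdot)$ and $\partial_2\psi(\cdot,\bar z)$ are injective. In case (H) these three properties hold globally. Using Proposition~\ref{prop:valley}, we take $\tau_0$ so small that $2\sup_{S^\circ}\cA<c$.

\section{The landscape}
\label{s:landscape}

\subsection{The proof of Proposition~\ref{prop:valley}}
By \eqref{eq:landscape}, $\Lambda_z$ is subharmonic in $D$. It equals $-\infty$ at the charges, and elsewhere it is $C^{1,1}$ and harmonic off $S$. Since $\nabla R=0$ on $S$, its only critical point in $S$ is $z$. The other critical points are zeros of a holomorphic function which does not vanish near $\partial S$ or near the charges. Hence they are finite in number on compact subsets of $D$.

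For the levels $t$ in Problem~\ref{problem}, the minimum of $\Lambda_z$ over $G_z(t)$ is attained at $z$. Therefore $\Lambda_z\ge0$ on $G_z$. Gradient descent from a point of $G_z$ stays in $G_z$, so
\begin{equation}\label{eq:descent}
u\notin G_z\quad\text{if }\ |\nabla\Lambda_z|\ge\cA(z)/r\ \text{ on }\ \overline{\D}(u,r)\subset D .
\end{equation}

Consider (H) with $X=\C$. If $V_0(u)-\bar zu$ is not constant, then $\Lambda_z$ takes negative values, so $\cA(z)<\infty$. Also $|\nabla\Lambda_z|$ is bounded below near infinity, so $G_z$ is bounded by \eqref{eq:descent}. If $V_0(u)-\bar zu$ is constant, there is a charge, so again $\cA(z)<\infty$, and now $\Lambda_z\to+\infty$ at infinity.

Consider (A). If $Q\le\delta$ on $\D(0,r)$, then $0\le\cQ\le\delta+\tau\log^+|u/r|^2$. So as $\tau\to0$, $\cQ\to0$ locally uniformly and $S$ shrinks to the origin. A bounded component of $\Omega$ would lie in $D$, and there $R$ would be positive and subharmonic with zero boundary values. Hence $\Omega$ is connected. Uniformly in $z\in S^\circ$, we have $\Lambda_z\to-2\Re\psi(\cdot,0)$ on $D$, with convergence of the gradients away from the origin. The limit is harmonic and nonconstant, so there is a path from the origin along which it is nonpositive and finally negative. As $\Lambda_z\ge0$ on $G_z$, this forces $\sup\cA\to0$. By \eqref{eq:descent}, for small $\tau$ the valleys avoid a fixed circle about the origin on which the limit has no critical point.

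Let $G_z$ be confined. Then $\Lambda_z=\cA(z)$ on $\partial G_z$, and $G_z$ is simply connected by the maximum principle. If $\partial G_z$ contained no critical point, a slightly higher level would be allowed in Problem~\ref{problem}. Near a pass $v$ there is a holomorphic coordinate $\zeta$ with
\begin{equation}\label{eq:normal}
\Lambda_z=\cA(z)+\Re\zeta^\ell,\qquad \ell\ge2 .
\end{equation}
Only one of the sectors where $\Re\zeta^\ell<0$ belongs to $G_z$. Otherwise a Jordan curve in $G_z\cup\{v\}$ would enclose points where $\Lambda_z>\cA(z)$, contrary to the maximum principle. Hence $\partial G_z$ is a piecewise $C^1$ Jordan curve. \qed

\subsection{The contour}
Fix $z_0\in S^\circ$. Near each pass, take the two rays $\zeta^\ell\ge0$ adjacent to the sector occupied by $G_{z_0}$. Join these to a copy of $\partial G_{z_0}$ pushed slightly outward along the gradient. We obtain a piecewise smooth Jordan curve $\gamma$, as close to $\partial G_{z_0}$ as we like, with
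\begin{equation}\label{eq:contour}
\Lambda_{z_0}>\cA(z_0)\quad\text{on $\gamma$, except at the passes.}
\end{equation}
Its interior $G$ contains all of $\overline{G_{z_0}}$ except the passes. The closure $\overline G$ contains no further critical points, and it has a simply connected neighborhood without charges, on which $L_z$ is defined.

The set $\{\cD(\cdot,z_0)\le\cA(z_0)\}$ is convex and $R\ge0$, so it lies in $\overline{G_{z_0}}$. It contains no pass, because $R>0$ at the passes. Thus
\begin{equation}\label{eq:ball}
\{\cD(\cdot,z_0)\le\cA(z_0)\}\Subset G .
\end{equation}

\subsection{Dependence on the point}

\begin{lem}\label{lem:dep}
\textup{(a)} If the passes $v_j$ of $z_0$ are nondegenerate, then $\cA(z)=\min_j\Lambda_z(v_j(z))$ for $z$ near $z_0$, and $G_z$ lies inside a small deformation of $\gamma$ through the points $v_j(z)$.

\textup{(b)} $U_0$ is harmonic on $S^\circ\setminus\Sigma$. The skeleton, and each set $\{z\in S^\circ:\cD(z,w)-\cA(z)=\mathrm{const}\}$, is covered by countably many analytic arcs and points.

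\textup{(c)} $U_0$ is harmonic near each regular point $p$ of $\partial S$, and $G_z$ shrinks to $p$ as $z\to p$.
\end{lem}

\begin{proof}
(a) By the Morse lemma, we can deform $\gamma$ near $v_j$ to follow the ridge of $\Lambda_z$ through $v_j(z)$. On the new curve $\Lambda_z\ge\min_j\Lambda_z(v_j(z))$, and $z$ is the only critical point inside it. Conversely, $v_j(z)\in G_z(t)$ whenever $t>\Lambda_z(v_j(z))$.

(b) A point $u\in\Omega$ is critical for at most one $z=\sigma(u)$, and $\sigma$ is antiholomorphic where it is defined. The degenerate critical points are the countably many critical points of $\sigma$. The others move along countably many local inverses $v(z)$ of $\sigma$. For each of these, $h_v(z)=Q(z)-\Lambda_z(v(z))$ is harmonic, with
\[
\bar\partial h_v(z)=\partial_2\psi(v(z),\bar z).
\]
By (a), $U_0=h_v$ locally off $\Sigma$. As $\partial_2\psi(\cdot,\bar z)$ is injective, the differences $h_v-h_{v'}$ and $h_v-2\Re\psi(w,\bar z)$ are nonconstant harmonic functions. The sets in question are covered by their level sets and the critical values of $\sigma$.

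(c) Near $p$, $R$ is real-analytic up to the boundary on the exterior side, with second normal derivative $4\varDelta Q$. Let $d=\operatorname{dist}(z,\partial S)$ and let $\mathrm n$ be the outer normal at the nearest boundary point. As $z\to p$,
\[
\frac{\Lambda_z(z+d\,\mathrm n\,\xi)}{d^2\varDelta Q(p)}\longrightarrow|\xi|^2-2(\Re\xi-1)_+^2\qquad\text{in }C^1_{\rm loc}.
\]
The limit has a bounded valley with the single nondegenerate pass $\xi=2$. The argument of (a) shows that $z\notin\Sigma$, that $G_z$ has diameter $\OO(d)$, and that $\cA(z)=\OO(d^2)$. So $U_0$ is harmonic on both sides of $\partial S$, and by the formula for $\bar\partial h_v$ it is $C^1$ across it.
\end{proof}

\section{The local part and the edge part}
\label{s:split}

\subsection{Splitting the kernel}
Fix $z_0\in S^\circ$ and its contour $\gamma=\partial G$. For $z$ near $z_0$ put
\[
\rho_z=1_GL_z,\qquad \eta_z=\rho_z-\Pi\rho_z .
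\]
We call $\eta_z$ the \emph{edge part}. The landscape enters through the relations
\begin{equation}\label{eq:size}
|L_z|^2\e^{-mQ}\asymp m^2\e^{m(Q(z)-\cD(\cdot,z))},\qquad
|L_z|^2\e^{-m\cQ}\asymp m^2\e^{m(Q(z)-\Lambda_z)} .
\end{equation}

\begin{prop}\label{prop:split}
Let $z_0,w_0\in S^\circ$. For each compact $T$ and each $\delta>0$, we have for $z$ near $z_0$ and $w$ near $w_0$
\begin{gather}
\|\eta_z\|^2+\int_T|\eta_z|^2\e^{-m\cQ}\dA\le C\e^{\delta m}N(z_0)^2,\label{eq:upper}\\
\|\kk_z-\Pi\rho_z\|\le\eps N(z_0),\label{eq:proj}\\
\kk(z,w)=1_\cG(z_0,w_0)\,L_w(z)-\langle\eta_w,\eta_z\rangle+\eps N(z_0)N(w_0).\label{eq:split}
\end{gather}
\end{prop}

\begin{proof}
Take a smooth $\chi$ which equals $1_G$ outside a thin collar of $\gamma$, in which $\Lambda_{z_0}>\cA(z_0)-\delta/2$. Let $s$ be given by \eqref{eq:Hor} for $F=L_z\bar\partial\chi$. Then $\chi L_z-s\in\cP_n$, so $\eta_z=f-\Pi f$ with $f=(1_G-\chi)L_z+s$. By \eqref{eq:size} and \eqref{eq:Hor}, $f$ obeys the bound \eqref{eq:upper}, with room for powers of $m$. By \eqref{eq:BW}, so does $\Pi f$.

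For the other claims, we construct functions $\kappa_z$ with
\begin{equation}\label{eq:kappa}
\|\kappa_z-\rho_z\|+\|\Pi\kappa_z-\kk_z\|\le\eps N(z_0)
\end{equation}
and such that, up to errors $\eps N(z_0)N(w_0)$,
\begin{equation}\label{eq:kappa2}
\kk(z,w)=\langle\Pi\kappa_w,\Pi\kappa_z\rangle,\qquad
\langle\kappa_w,\kappa_z\rangle=1_\cG(z_0,w_0)L_w(z).
\end{equation}
Then \eqref{eq:proj} follows at once. So does \eqref{eq:split}, since
\[
\langle\Pi\kappa_w,\Pi\kappa_z\rangle=\langle\kappa_w,\kappa_z\rangle-\langle\kappa_w-\Pi\kappa_w,\kappa_z-\Pi\kappa_z\rangle,
\]
and by \eqref{eq:upper} and \eqref{eq:kappa} we may replace $\kappa-\Pi\kappa$ by $\eta$. Note that if $(z_0,w_0)\notin\cG$, then any branch of $L_w(z)$ is of the size of the error.

In case (A), take $\kappa_z=1_YL_z$. The first term in \eqref{eq:kappa} is controlled by \eqref{eq:ball} and \eqref{eq:size}. The rest follows from \eqref{eq:DHS}, applied to polynomials and to $L_w$, because $c>\cA(z_0)+\cA(w_0)$.

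In case (H), by \eqref{eq:ball} there is $r$ with $r^2>\cA(z_0)$ and $\D(z_0,r)\Subset G$. Take
\[
\kappa_z=(1-\e^{-mr^2})^{-1}\,1_{\D(z,r)}L_z .
\]
By the mean value property, $\langle f,\kappa_z\rangle=f(z)$ for holomorphic $f$. Hence $\Pi\kappa_z=\kk_z$, and \eqref{eq:kappa} follows from \eqref{eq:size}. Let $r'$ be the radius chosen for $w_0$. If $\D(z,r)$ and $\D(w,r')$ are disjoint, then $\langle\kappa_w,\kappa_z\rangle=0$ and $(z_0,w_0)\notin\cG$. If they meet, $V$ has a single-valued branch on their union, and multiplication by $\e^{mV}$ reduces the computation of $\langle\kappa_w,\kappa_z\rangle$ to the case $V=0$. In that case $\kappa_z-L_z$ and $\kappa_w-L_w$ are orthogonal to the Fock space, so
\[
|\langle\kappa_w,\kappa_z\rangle-L_w(z)|=|\langle\kappa_w-L_w,\kappa_z-L_z\rangle|
\le Cm\,\e^{m(Q(z)+Q(w)-r^2-r'^2)/2}.
\]
This proves \eqref{eq:kappa2}.
\end{proof}

\subsection{Cauchy transforms}
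For $\eta\perp\cP_n$, and for $w\in\Omega$, put
\[
\Psi_\eta=\cC(\bar\eta\,\e^{-mQ}),\qquad
\Psi^w(u)=\cC(\overline{\kk_w}\,\e^{-mQ})(u)-\frac1{u-w}.
\]
The product $\kk_w\Psi^w/\kk(w,w)$ is the $\partial$-derivative of the potential in \cite[\S3.3]{HW-B}. Green's formula gives
\begin{equation}\label{eq:G1}
\langle\eta_z,\eta\rangle=\langle\rho_z,\eta\rangle=\frac1{2\pi\ii}\oint_\gamma L_z\Psi_\eta\,\dd u .
\end{equation}
Applied to $\langle\rho_z,\kk_w\rangle$ with $w\notin\gamma$, and combined with \eqref{eq:proj} and \eqref{eq:BW}, it gives
\begin{equation}\label{eq:G2}
\kk(w,z)=1_G(w)L_z(w)+\frac1{2\pi\ii}\oint_\gamma L_z\Psi^w\,\dd u+\eps N(z_0)N(w).
\end{equation}

\begin{lem}\label{lem:Psi}
Let $\Psi$ be either $\Psi_\eta$ with $\|\eta\|\le1$, or $\Psi^w/N(w)$. For each compact set $T$ and each compact piecewise smooth curve $\Gamma$, avoiding $w$ in the second case,
\[
\int_T|\Psi|^2\e^{m\cQ}\dA+\int_\Gamma|\Psi|^2\e^{m\cQ}|\dd u|\le\e^{\oo(m)},
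\]
uniformly in $\eta$ and locally uniformly in $w$. If $T\subset\Omega$, then $\int_T|\bar\partial\Psi|^2\e^{m\cQ}\dA=\eps$.
\end{lem}

\begin{proof}
Let $F$ be supported in $T$ and let $s$ be as in \eqref{eq:Hor}. By Fubini's theorem, orthogonality and the reproducing property,
\[
\int F\Psi_\eta\,\dA=-\langle s,\eta\rangle,\qquad
\int F\Psi^w\dA=s(w)-\langle s,\kk_w\rangle .
\]
In the second case $s$ is holomorphic near $w$, so $s(w)$ is controlled by \eqref{eq:Hor} on a larger compact set and the mean value inequality. The bound on $T$ follows by duality. Next, $\int_T|\bar\partial\Psi|^2\e^{m\cQ}\dA\le Cm\,\e^{-m\min_TR}$, which gives the last claim. Finally, for a disk $B$, the $L^2$-norm of $\Psi$ on $\Gamma\cap\frac12B$ is at most a constant times $\|\Psi\|_{L^2(B)}+\|\bar\partial\Psi\|_{L^2(B)}$, by the trace theorem. Cover $\Gamma$ by disks on which $\cQ$ is almost constant.
\end{proof}

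By \eqref{eq:contour} and \eqref{eq:size}, it follows that
\begin{equation}\label{eq:int}
\Big|\oint_\gamma L_{z_0}\Psi\,\dd u\Big|\le\e^{\oo(m)}N(z_0).
\end{equation}
Moreover, for $z$ near $z_0$, the part of $\gamma$ outside any fixed neighborhood of the passes contributes only $\eps N(z_0)$ to $\oint_\gamma L_z\Psi\,\dd u$.

\section{Ruling out cancellation}
\label{s:lower}

\subsection{Propagation of smallness}
Consider sequences $f_m$ of functions on open subsets of $\Omega$. We attach the sign $+$ to Cauchy transforms, and the sign $-$ to kernels and edge parts. Call $f_m$ \emph{tame} at a point if, on a disk about it,
\[
f_m\e^{\pm mg}=a_m+\omega_m,
\]
where $a_m$ is holomorphic with $\sup|a_m|\le\e^{\oo(m)}$, and $\omega_m$ is exponentially small in $L^2$, on the disk and on each piecewise smooth curve in it. Call $f_m$ \emph{negligible} at the point if, in addition, $a_m$ is exponentially small on some disk about it. This does not depend on the splitting.

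By the two-constants theorem, holomorphic functions which are $\e^{\oo(m)}$ on a disk and exponentially small on a subdisk are exponentially small on all compact subsets. Hence:
\begin{equation}\label{eq:prop}
\parbox{0.82\textwidth}{\emph{A sequence which is tame throughout a connected open set, and negligible at one of its points, is negligible at all of them.}}
\end{equation}
The same holds for subsequences. We call a tame sequence \emph{sharp} at a point if no subsequence is negligible there. This means that $\sup|a_m|\ge\e^{-\oo(m)}$ on every disk about the point. By \eqref{eq:prop}, sharpness also propagates.

The sequences $\Psi$ of Lemma~\ref{lem:Psi} are tame on $\Omega$, except at $w$ in the second case. To see this, take $\omega_m=\cC(1_B\e^{mg}\bar\partial\Psi)$ on a disk $B$.

\subsection{The edge part is sharp}

\begin{lem}\label{lem:edge}
Let $z_m\to z_0\in S^\circ$ and $f_m=\eta_{z_m}/N(z_0)$. Then $f_m$ is tame on $\Omega$ away from the passes of $z_0$. At these points it is sharp, in every component of $\Omega$ which contains a pass. Moreover, $\|\eta_{z_m}\|=\e^{\oo(m)}N(z_0)$.
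\end{lem}

\begin{proof}
The function $\eta_{z_m}$ is $1_GL_{z_m}$ minus a polynomial. Near a point of $\gamma\cap\Omega$ which is not a pass, the first term may be put into $\omega_m$, by \eqref{eq:contour} and \eqref{eq:size}. So tameness follows from \eqref{eq:upper}.

Let $v$ be a pass, and let $B=\{|\zeta|<r\}$ be a small disk in the coordinate \eqref{eq:normal}. Suppose that a subsequence is negligible at some point of the component of $v$. By \eqref{eq:prop}, it is negligible along $\partial B$. The function $h_m=\e^{m\psi(\cdot,\bar z_0)}/L_{z_m}$ is holomorphic near $\overline B$, and $|h_m|=\e^{\oo(m)}$. Therefore
\[
\eps=\oint_{\partial B}h_mf_m\e^{-mg}\,\dd u=\frac1{N(z_0)}\int_{\partial B\cap G}\e^{m(\psi(u,\bar z_0)-g(u))}\dd u,
\]
the polynomial dropping out by Cauchy's theorem. Up to a unimodular constant, the right-hand side is $\int\e^{-m\zeta^\ell/2}\dd u$. Deform the arc onto the two rays $\zeta^\ell\ge0$ which bound $G\cap B$. Since $1-\e^{2\pi\ii/\ell}\neq0$, the integral is of exact order $m^{-1/\ell}$. This is a contradiction.

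Finally, suppose that $\|f_m\|\le\e^{-\delta m}$ along a subsequence. Then this subsequence is negligible wherever $R<\delta$ and it is tame. Such points exist in every component of $\Omega$, which contradicts sharpness. The upper bound is \eqref{eq:upper}.
\end{proof}

\subsection{The saddle point does not cancel}
The amplitude in the next lemma is known only on the exponential scale, and it may have many zeros near the pass.

\begin{lem}\label{lem:cancel}
Let $z_0\in S^\circ\setminus\Sigma$ have pass $v$. Let $\Psi$ be as in Lemma~\ref{lem:Psi}, with $w\notin\gamma$ in the second case, and suppose that $\Psi$ is sharp at $v$. Then there are $z_m\to z_0$ with
\[
\Big|\oint_\gamma L_{z_m}\Psi\,\dd u\Big|\ge\e^{-\oo(m)}N(z_0).
\]
\end{lem}

\begin{proof}
Write $\Psi\e^{mg}=a_m+\omega_m$ near a small closed disk $B$ centered at $v$. The term $\omega_m$ and the part of $\gamma$ outside $B$ contribute $\eps N(z_0)$.

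Fix a small $\beta>0$, and let $u_m$ maximize $|a_m(u)|\e^{-\beta m|u-v|^2}$ over $B$. By tameness and sharpness, the maximum is $\e^{\oo(m)}$, we have $u_m\to v$, and $|a_m(u_m)|=\e^{\oo(m)}$. With $\mu_m=2\beta\,\overline{(u_m-v)}$, maximality gives
\[
a_m(u)=a_m(u_m)\,\e^{m\mu_m(u-u_m)}A_m(u),\qquad A_m(u_m)=1,\qquad|A_m(u)|\le\e^{\beta m|u-u_m|^2}.
\]
Since $\partial_1\partial_2\psi\ne0$, we can choose $z_m\to z_0$ so that the phase
\[
\Phi_m(u)=\psi(u,\bar z_m)-g(u)+\mu_m(u-u_m)
\]
is stationary at $u_m$. Note that $2\Re\Phi_m(u_m)\to U_0(z_0)$.

Let $\lambda^2\partial^2\Lambda_{z_0}(v)=1$. Replace $\gamma\cap B$ by a short segment $u=u_m+\lambda x$ and two connecting arcs on which $\Lambda_{z_0}-\cA(z_0)$ has a positive lower bound. The arcs contribute $\eps N(z_0)$. On the segment,
\[
\Phi_m(u)-\Phi_m(u_m)=-\tfrac12(1+\oo(1))x^2+\OO(x^3),
\]
with real part at most $-x^2/3$. Put $x=y/\sqrt m$. The Schwarz lemma on the disk of radius $|y|+\beta^{-1/2}$ gives $|A_m-1|\le C\sqrt\beta\,|y|\,\e^{C\beta y^2}$. So the integral over the segment is
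\[
\pm\lambda\sqrt m\;b(v,\bar z_0)\,a_m(u_m)\,\e^{m\Phi_m(u_m)}\big(\sqrt{2\pi}+\OO(\sqrt\beta)+\oo(1)\big).
\]
For small $\beta$, this has modulus $\e^{\oo(m)}N(z_0)$.
\end{proof}

\section{The exponential rates}
\label{s:proofs}

\subsection{The proof of Theorem~\ref{thm:density}}
Let $z_m\to z_0\in S^\circ$, and apply \eqref{eq:split} with $z=w=z_m$. By Lemma~\ref{lem:edge},
\[
L_{z_m}(z_m)-\kk(z_m,z_m)=\|\eta_{z_m}\|^2+\eps N(z_0)^2=\e^{\oo(m)}N(z_0)^2 .
\]
Multiply by $\e^{-mQ(z_m)}$. As the sequence $z_m$ is arbitrary, $\cA$ is continuous on $S^\circ$ and the convergence is locally uniform. \qed

\subsection{The proof of Theorem~\ref{thm:rate}}
The functions $U_m=\frac1m\log|\kk(\cdot,w)|^2$ are subharmonic, and locally uniformly bounded above by \eqref{eq:BW}. We show that for almost every $z_0$,
\begin{enumerate}
\item[(i)] $\limsup U_m(z_0)\le U(z_0,w)$;
\item[(ii)] $\liminf U_m(z_m)\ge U(z_0,w)$ for some sequence $z_m\to z_0$.
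\end{enumerate}
This suffices, by \cite[Theorems 3.2.12--13]{Ho2}. Indeed, by (ii) the sequence is precompact in $L^1_{\rm loc}$. Any subharmonic limit is at most $U(\cdot,w)$ almost everywhere by (i), and at least $U(\cdot,w)$ almost everywhere by (ii) and Hartogs' lemma. Joint convergence then follows from the compactness of plurisubharmonic functions of $(z,\bar w)$ and Fubini's theorem.

By Lemma~\ref{lem:dep}, we may assume that $z_0\notin\partial S\cup\Sigma\cup Z_w$. There are four cases.

\subsubsection*{Both points in $\Omega$}
By \eqref{eq:BW}, (i) holds, and $\kk_w/N(w)$ is tame on $\Omega$ and sharp at $w$. So it is sharp at $z_0$, which is (ii).

\subsubsection*{The case $w\in S^\circ$, $z_0\in\Omega$}
Choose the contour of $w$ so that $z_0\in G$ if $z_0\in G_w$, and $z_0\notin\overline G$ otherwise. By \eqref{eq:proj} and \eqref{eq:BW}, near $z_0$,
\[
\kk(z,w)=1_G(z)L_w(z)-\eta_w(z)+\eps N(z_0)N(w).
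\]
By \eqref{eq:upper} and the mean value inequality, $|\eta_w(z_0)|\le\e^{\oo(m)}N(z_0)N(w)$. If $z_0\in G_w$, then $\Lambda_w(z_0)<\cA(w)$, and the first term dominates by \eqref{eq:size}. Otherwise the first term is absent, and (ii) follows from Lemma~\ref{lem:edge}.

\subsubsection*{The case $w\in\Omega$, $z_0\in S^\circ$}
We use \eqref{eq:G2} and \eqref{eq:int}. If $w\in G_{z_0}$, the first term of \eqref{eq:G2} dominates. Otherwise we choose $\gamma$ with $w\notin\overline G$, and (i) follows. For a small disk $B$ about $w$, Green's formula gives
\[
\frac1{2\pi\ii}\oint_{\partial B}\Psi^w\e^{m(g-g(w))}\dd u=-1+\eps .
\]
So no subsequence of $\Psi^w/N(w)$ is negligible along all of $\partial B$. By \eqref{eq:prop}, the sequence is sharp on $\Omega\setminus\{w\}$, and Lemma~\ref{lem:cancel} gives (ii).

\subsubsection*{Both points in $S^\circ$}
We use \eqref{eq:split}. By \eqref{eq:upper}, $|\langle\eta_w,\eta_{z_0}\rangle|\le\e^{\oo(m)}N(z_0)N(w)$. If $\cD(z_0,w)<\cA(z_0)+\cA(w)$, the local kernel dominates. Otherwise it is absent, and (i) follows. To prove (ii), let $\eta=\eta_w/\|\eta_w\|$. By Lemma~\ref{lem:edge} and \eqref{eq:G1} on the contour $\gamma_w$ of $w$,
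\[
\e^{\oo(m)}N(w)=\|\eta_w\|=\frac1{2\pi\ii}\oint_{\gamma_w}L_w\Psi_\eta\,\dd u .
\]
Hence no subsequence of $\Psi_\eta$ is negligible at all passes of $w$. Since $\Omega$ is connected, $\Psi_\eta$ is sharp everywhere in $\Omega$, in particular at the pass of $z_0$. Now \eqref{eq:G1} on the contour of $z_0$ and Lemma~\ref{lem:cancel} give $z_m\to z_0$ with
\[
|\langle\eta_w,\eta_{z_m}\rangle|=\|\eta_w\|\,|\langle\eta_{z_m},\eta\rangle|\ge\e^{-\oo(m)}N(z_0)N(w).
\]
This completes the proof. \qed

\subsection{The proof of Corollary~\ref{cor:zeros}}
Apply $\varDelta$ to Theorem~\ref{thm:rate}. Near infinity $U(\cdot,w)=\cQ+U_0(w)$, so the mass is $\tau$ and none escapes. Consider a point outside $Z_w\cup\Sigma$ which is not a non-regular point of $\partial S$. By Lemma~\ref{lem:dep}, $1_\cG(\cdot,w)$ is constant near it, and the corresponding expression for $U(\cdot,w)$ is harmonic.

If $w\in\Omega$, then $U(\cdot,w)=\cQ+U_0(w)$ on $\Omega$, so $\nu_w(\Omega)=0$. If $w\in S^\circ$, then $\partial G_w$ has an arc in $\Omega$ on which $\nabla\Lambda_w\ne0$. Near this arc $U(\cdot,w)$ is the larger of two harmonic functions which differ by $\Lambda_w-\cA(w)$. So the arc carries the positive density $\frac1{2\pi}|\partial\Lambda_w||\dd z|$. \qed

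\section{Deriving the global formula}
\label{s:global}

\subsection{The exterior asymptotics}
We mark with a subscript $t$ the objects which belong to the parameter $t$ in place of $\tau$, and let $P_j$ be the orthonormal polynomial of degree $j=tm$. We use the following results of \cite{HW-ONP}. There is $t_0>0$ such that for $|t-\tau|\le t_0$, $\partial S_t$ is an analytic Jordan curve depending smoothly on $t$, we have $\partial_tg_t=\log\phi_t$, and, uniformly in $t$,
\[
P_j=\Big(\frac m{2\pi}\Big)^{1/4}E_t\,\big(1+\OO(\tfrac1m)\big)\quad\text{off }S_t,\qquad
\Big\|P_j-\Big(\frac m{2\pi}\Big)^{1/4}\chi_0E_t\Big\|=\OO(\tfrac1m).
\]
Here $\chi_0$ is a cut-off function equal to one near the closure of $\C\setminus S_t$.

That paper assumes $Q\in C^2(\C)$. To reduce to this case, replace $Q$ outside a neighborhood of $S$ by a smooth, rapidly growing function larger than $\cQ$. For small $t_0$, \eqref{eq:BW} shows that the norms of the relevant polynomials change by factors $1+\eps$. So $P_j$ changes by $\eps$ in norm, which is harmless.

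Let $\Psi_j=\cC(\overline{P_j}\,\e^{-mQ})$. Orthogonality gives the identity $P_j\Psi_j=\cC(|P_j|^2\e^{-mQ})$ of \cite{HW-B}. By Laplace's method across $\partial S_t$, the right-hand side is the Cauchy transform $\phi_t'/\phi_t$ of harmonic measure, up to $\OO(1/m)$, on compact subsets of the exterior.

Fix a compact $T\subset\Omega$ and let $t_0$ be small. On $T$, for $|l|\le m^{1/4}$, we obtain
\begin{equation}\label{eq:Pj}
P_{n+l}\approx\Big(\frac m{2\pi}\Big)^{1/4}E\phi^l,\qquad
\Psi_{n+l}\approx\Big(\frac m{2\pi}\Big)^{-1/4}\frac{\phi'}{E\phi^{l+1}},
\end{equation}
with relative errors $\OO((1+l^2)/m)$. For all $|l|\le t_0m$, the same expressions give upper bounds, up to a factor $C\e^{\delta|l|}$ where $\delta\to0$ as $t_0\to0$. Put $n_\pm=n\pm\lfloor t_0m\rfloor$.

\begin{lem}\label{lem:ext}
On $T$, with relative errors $\OO(1/m)$,
\begin{gather}
\kk(u,w)\approx\sqrt{\frac m{2\pi}}\,\frac{E(u)\overline{E(w)}}{\phi(u)\overline{\phi(w)}-1},\qquad
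\Psi^w(u)\approx\frac{\phi'(u)}{\phi(u)E(u)}\cdot\frac{E(w)}{\phi(w)/\phi(u)-1},\label{eq:ext1}\\
\sum_{n\le j<n_+}\overline{\Psi_j(u)}\,\Psi_j(u')\approx\sqrt{\frac{2\pi}m}\;
\overline{\Big(\frac{\phi'}{\phi E}\Big)(u)}\,\Big(\frac{\phi'}{\phi E}\Big)(u')\,
\frac1{1-1/(\overline{\phi(u)}\phi(u'))}.\label{eq:ext2}
\end{gather}
\end{lem}

\begin{proof}
Summing a geometric series in \eqref{eq:Pj} gives \eqref{eq:ext2}. It also gives the formula for $\kk$, since the degrees below $n_-$ contribute exponentially less, by \eqref{eq:BW} at the parameter $\tau-t_0$.

Let $\Psi^w_\pm$ be the function $\Psi^w$ formed with $n_\pm$ in place of $n$. Then
\[
\Psi^w=\Psi^w_+-\sum_{n\le j<n_+}P_j(w)\Psi_j=\Psi^w_-+\sum_{n_-\le j<n}P_j(w)\Psi_j .
\]
By Lemma~\ref{lem:Psi}, away from $w$,
\[
|\Psi^w_\pm(u)|^2\le\exp\big(m[\cQ_{\tau\pm t_0}(w)-\cQ_{\tau\pm t_0}(u)]+\oo(m)\big).
\]
The bound is pointwise because \eqref{eq:BW} controls $\bar\partial\Psi^w_\pm$ pointwise. Enlarge $T$ to an annulus bounded by two level curves of $|\phi|$, with the original $T$ in its interior. On the outer curve we use the first identity, and on the inner curve the second. Since $\partial_t\cQ_t=\log|\phi_t|^2$, the term $\Psi^w_\pm$ is then exponentially smaller than the sum, and both geometric series give \eqref{eq:ext1}. The quotient of the two sides of this formula has no pole at $w$, and its $\bar\partial$-derivative is exponentially small on the annulus. It equals $1+\OO(1/m)$ on the boundary, hence also inside, by the Cauchy--Pompeiu formula and the maximum principle.
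\end{proof}

\subsection{The proof of Theorem~\ref{thm:global}}
If $z_0,w_0\in\Omega$, the claim is \eqref{eq:ext1}. So by symmetry we may assume that $z_0\in S^\circ$. We let $\gamma$ follow the ridges through the points $v=v(z)$, as in Lemma~\ref{lem:dep}(a), which does not affect the estimates of \S\ref{s:split}. Let $\gamma_v$ be a short arc of $\gamma$ about $v$. For $h$ holomorphic near $v$, the saddle point method and \eqref{eq:branch} give
\begin{equation}\label{eq:saddle}
\frac1{2\pi\ii}\int_{\gamma_v}L_z\,\frac{\phi'}{\phi E}\,\big(h+\OO(\tfrac1m)\big)\,\dd u
=\sqrt{\frac m{2\pi}}\;\overline{E_v(z)}\,\big(h(v)+\OO(\tfrac1m)\big).
\end{equation}
The error in the integrand need not be holomorphic, because we integrate along the path of steepest descent.

Suppose that $w_0\in\Omega$. As $w_0$ is not a pass, we can choose $\gamma$ so that $w_0\in G$ if $w_0\in\overline{G_{z_0}}$, and $w_0\notin\overline G$ otherwise. Insert \eqref{eq:ext1} in \eqref{eq:G2}, and apply \eqref{eq:saddle} with $h=E(w)/(\phi(w)/\phi-1)$. Since $1/\phi(v)=\overline{\phi_v(z)}$, we obtain the complex conjugate of the claimed formula.

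Suppose that $w_0\in S^\circ$. Let $\eta^+$ denote the edge parts formed with $n_+$ in place of $n$, using the same contours. Then
\[
\langle\eta_w,\eta_z\rangle=\sum_{n\le j<n_+}\overline{\langle\rho_z,P_j\rangle}\,\langle\rho_w,P_j\rangle+\langle\eta_w^+,\eta_z^+\rangle .
\]
We have $\cQ_{\tau+t_0}\ge\cQ$, with strict inequality at the passes. So the proof of \eqref{eq:upper} shows that the last term is $\eps N(z_0)N(w_0)$. Express each factor in the sum by \eqref{eq:G1}. By Lemma~\ref{lem:Psi}, which is uniform in $j$, only the arcs $\gamma_v$ and $\gamma_{v'}$ about the passes matter. Insert \eqref{eq:ext2} and apply \eqref{eq:saddle} in both variables. This gives
\[
\langle\eta_w,\eta_z\rangle=\sqrt{\frac m{2\pi}}\sum_{v,v'}\frac{E_v(z)\overline{E_{v'}(w)}}{1-\phi_v(z)\overline{\phi_{v'}(w)}}\big(1+\OO(\tfrac1m)\big),
\]
and the claim follows from \eqref{eq:split}. In both cases, the errors $\eps N(z_0)N(w_0)$ are absorbed by the $\OO(1/m)$ of any one term when $(z,w)$ is close to $(z_0,w_0)$. \qed

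\end{document}
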